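\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Poles of Eisenstein series on non-arithmetic surfaces.}
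\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on every non-arithmetic hyperbolic surface of finite area with cusps, infinitely many poles of the Eisenstein series lie at least a fixed distance to the right of the line $\Re s=1/4$. Thus Selberg's lower bound $1/4$ for their limiting real part, which is an equality for the modular surface under the Riemann hypothesis, can be attained only by arithmetic surfaces. The proof combines an approximate Poisson summation formula for discrete orbits in the plane with a count of orbit points near families of parallel lines.
\end{abstract}

\maketitle

\section{Introduction}

For a non-uniform lattice $\Gamma\leq\SL_2(\R)$ containing $-I$, with $\kappa$ cusps, the constant terms of the Eisenstein series $E_\fa(z,s)$ form the $\kappa\times\kappa$ scattering matrix $\Phi(s)$. The non-real poles $\varrho$ of $\varphi=\det\Phi$, called resonances, lie in $\Re s<\frac12$. For $\Gamma=\SL_2(\Z)$ they are the points at which $2\varrho$ is a non-trivial zero of $\zeta$, so the Riemann hypothesis places them all on $\Re s=\frac14$. This line matters for every lattice. Selberg \cite{Selberg} proved that
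\begin{equation}\label{eq:Selberg}
\sum_{0<\Im\varrho\leq T}\left(\tfrac12-\Re\varrho\right)\ \sim\ \frac{\kappa}{4\pi}\,T\log T,
\end{equation}
and that the resonances with $\Re\varrho<\frac14-\epsilon$ contribute only $O_\epsilon(T)$ to this sum. See \cite{Kelmer} for an account of these results and their extension to higher dimensions.

We are interested in how far to the right the resonances of a given lattice extend. Let $N(\sigma,T)$ be the number of resonances with $\Re\varrho>\sigma$ and $0<\Im\varrho\leq T$, counted with multiplicity, and let $\beta_\infty=\beta_\infty(\Gamma)$ be the infimum of those $\sigma$ for which $N(\sigma,T)$ is bounded in $T$. This is the counterpart, for scattering poles in finite area, of the essential spectral gap studied by Jakobson and Naud \cite{JN}. Selberg's theorem gives
$$\tfrac14\leq\beta_\infty(\Gamma)\leq\tfrac12 .$$
One expects the value $\frac14$ to be a purely arithmetic phenomenon.

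\subsection{The non-arithmetic case}\

Our main result confirms this expectation.

\begin{thm}\label{thm:main}
For every non-arithmetic non-uniform lattice $\Gamma$, we have $\beta_\infty(\Gamma)>\frac14$. More precisely, there are constants $C_0,\eta_0>0$ depending on $\Gamma$ such that, for any $0<\eta\leq\eta_0$ and all sufficiently large $T$,
\begin{equation}\label{eq:main}
N(\tfrac14+\eta,T)\ \geq\ T^{1-C_0\eta}.
\end{equation}
\end{thm}

The theorem applies, for example, to each Hecke triangle group $G_q$ with $q\neq3,4,6,\infty$.

\begin{rem}
The work of Phillips and Sarnak \cite{PS} suggests that a generic lattice has $\asymp T^2$ resonances up to height $T$, which by \eqref{eq:Selberg} would force $\beta_\infty=\frac12$. The theorems of Wolpert \cite{Wolpert} and Luo \cite{Luo} in this direction assume bounds on eigenvalue multiplicities and concern generic members of a deformation family. Selberg \cite{Selberg} also used deformations to produce poles close to the critical line. For individual groups there are numerical studies, such as \cite{LS}. To our knowledge, no improvement of the bound $\beta_\infty\geq\frac14$ was known for any explicit lattice.
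\end{rem}

\subsection{Closed horocycles and discrete orbits}\

On the modular surface, the Riemann hypothesis is equivalent to the equidistribution of closed horocycles of length $1/y$ at the rate $O(y^{3/4-\epsilon})$, see \cite{Zagier,Sarnak}. It is also expected that the number of primitive integer vectors of norm at most $R$ has error term $O(R^{1/2+\epsilon})$. Both statements fail for non-arithmetic lattices, even if finitely many secondary terms are allowed.

For a cusp $\fa$ with scaling matrix $\sigma_\fa$, let $V_\fa=\Gamma\sigma_\fa e_1\subset\R^2$ be the associated discrete orbit. Upper bounds for the error in counting such orbits are given in \cite{BNRW}. By a \emph{main term} in a variable $y$ we mean a finite linear combination of functions $y^\lambda(\log y)^k$, with $\lambda\in\C$ and $k\in\Z_{\geq0}$.

\begin{cor}\label{cor}
If $\Gamma$ is non-arithmetic, then there are $\eta>0$ and a cusp $\fa$ with the following properties.
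\begin{enumerate}
\item For some $f\in C_c^\infty(\Gamma\backslash\bH)$, the average $\int_0^1f(\sigma_\fa(x+iy))\,dx$ is not a main term plus $O(y^{3/4-\eta})$ as $y\to0$.
\item For almost every $g\in\SL_2(\R)$, the count $\#\{v\in V_\fa:|g^{-1}v|\leq R\}$ is not a main term plus $O(R^{1/2+2\eta})$ as $R\to\infty$.
\end{enumerate}
\end{cor}

\subsection{Mean square oscillation of the scattering matrix}\

Theorem \ref{thm:main} comes from two opposing estimates for the normalized scattering matrix
$$\Psi(s)=\pi^{1-2s}\frac{\Gamma(s)}{\Gamma(1-s)}\Phi(s),\qquad \psi(t)=\Psi(\tfrac12+it).$$
The matrix $\psi(t)$ is unitary. Fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $W\geq2$ let
$$k_W(t)=\frac1\pi\int_\R\chi\Big(\frac{u}{\log W}\Big)e^{-2itu}\,du,$$
an approximate identity at scale $1/\log W$. Given $R,Z\geq2$, we measure the oscillation of $\psi$ below this scale by
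$$\Delta(W)^2=\Delta_{R,Z}(W)^2=\sup_{R\leq T\leq RZ}\ \frac1T\int_{R^{1/2}\leq|t|\leq T}\|\psi(t)-\psi*k_W(t)\|^2\,dt .$$
Most of the work goes into the following lower bound.

\begin{thm}\label{thm:lower}
Let $\Gamma$ be non-arithmetic and let $0<d\leq\frac14$. There is $A\geq4$ such that, if $X$ is sufficiently large, $Y=X^A$, $Z=Y^A$ and $R\geq Z^A$, then $\Delta(W)>W^{-d}$ for at least one $W\in\{X,Y,Z\}$.
\end{thm}

In the other direction, a shortage of resonances makes $\psi$ smooth.

\begin{thm}\label{thm:upper}
For any non-uniform lattice $\Gamma$ there is $d\in(0,\frac14]$ with the following property. Let $0<\eta\leq\frac1{100}$, let $R$ be sufficiently large and let $Z\leq R^{1/4}$. If $N(\frac14+\eta,2RZ)\leq R/Z$, then
$$\Delta(W)\ll_\eta W^{-d}\qquad\text{for }R^{\eta/d}\leq W\leq Z.$$
\end{thm}

\begin{rem}
The idea behind Theorem \ref{thm:lower} is that, when $\Delta$ is small, the orbits $V_\fa$ satisfy a Poisson summation formula with a short dual sum. Positivity then forces many orbit points to lie near equally spaced parallel lines, and the parabolic elements of $\Gamma$ show that this requires arithmeticity. The use of parabolic elements to play non-arithmeticity against discreteness is familiar from work on trace sets \cite{GL} and on holonomy vectors \cite{Wu}.
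\end{rem}

\subsection*{Outline}
Section \ref{sec:sum} establishes the summation formula, and Section \ref{sec:lower} uses it to prove Theorem \ref{thm:lower}. Theorem \ref{thm:upper} is proved in Section \ref{sec:upper}. The two are combined in Section \ref{sec:proof}, and Section \ref{sec:sharp} discusses the limits of the result.

\subsection*{Notation}
Implied constants may depend on $\Gamma$ and on fixed auxiliary functions, and other dependence is shown by subscripts. Matrices carry the operator norm, $\|\cdot\|_\T$ is the distance to the nearest integer, $e(x)=e^{2\pi ix}$ and $x\wedge y=x_1y_2-x_2y_1$. The Fourier transforms on $\R$ and $\R^2$ are
$$\hat a(\theta)=\int a(c)e(-\theta c)\,dc,\qquad\hat F(\xi)=\int F(y)e(-\xi\wedge y)\,dy .$$
The second commutes with the action of $\SL_2(\R)$. A function on $\R$ or $\R^2$ has \emph{width} $R$ if it is $O_j((1+|y|/R)^{-j})$ for every $j$, uniformly in all parameters. It has \emph{bandwidth} $B$ if its Fourier transform is supported in $|\xi|\leq B$.

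\section{A summation formula}\label{sec:sum}

\subsection{Background}
We use the following standard facts, see \cite[Chapters 3, 6 and 11]{Iwaniec}. The matrix $\Phi(s)$ is symmetric, with $\Phi(s)\Phi(1-s)=I$ and $\Phi(\bar s)=\overline{\Phi(s)}$. It is holomorphic in $\Re s\geq\frac12$ apart from finitely many simple poles $1=s_0>s_1>\dots>\frac12$, and it is bounded for $\frac12\leq\Re s\leq2$, $|\Im s|\geq1$. The determinant $\varphi$ is meromorphic of finite order. We put $s_*=s_1$ if this pole exists and $s_*=\frac12$ otherwise.

Number the cusps $1,\dots,\kappa$, conjugate $\Gamma$ so that $\sigma_1=I$, and let $V=\bigcup_\fa V_\fa$. For each $x\in V$, the parabolic map $y\mapsto y+(x\wedge y)x$ lies in $\Gamma$. By Shimizu's lemma \cite{Shimizu},
\begin{equation}\label{eq:sep}
|x\wedge x'|\geq1\qquad\text{for }x,x'\in V,\ x'\neq\pm x .
\end{equation}
Hence $|x|\gg1$ on $V$, and $V$ has $O(r^2)$ elements of norm at most $r$. We write
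$$\mu(F)=\sum_{v\in V_1}F(v),$$
so that $\mu(|F|)\ll R^2$ if $F$ has width $R\geq1$.

For an even Schwartz function $F$ on $\R^2=\C$, define
$$\ell_{s,\omega}(F)=\int_0^\infty F(re^{i\omega})r^{2s-1}dr,\qquad F_k(s)=\frac1{2\pi}\int_0^{2\pi}\ell_{s,\omega}(F)e^{-2ik\omega}d\omega .$$
Then $\|F\|_2^2$ is a constant multiple of $\sum_k\int|F_k(\frac12+it)|^2dt$. Let
$$P_k(s)=\prod_{0\leq j<|k|}\frac{1-s+j}{s+j}.$$
The Fourier transform acts on the $k$th angular component as the Hankel transform of order $2k$. The Mellin transform of the Bessel function $J_{2k}$ therefore gives
\begin{equation}\label{eq:Hankel}
\hat F_k(s)=\pi^{1-2s}\frac{\Gamma(s)}{\Gamma(1-s)}P_k(1-s)F_k(1-s),\qquad0<\Re s<1.
\end{equation}

For a $\kappa$-tuple $\bG=(G_\fa)$ of even Schwartz functions, consider the incomplete Eisenstein series
$$\Theta\bG(g)=\sum_\fa\sum_{v\in V_\fa}G_\fa(g^{-1}v)$$
on $\Gamma\backslash\SL_2(\R)$. Its mean is $\rho\sum_\fa\int G_\fa$, for a constant $\rho>0$. Define a unitary involution $S$ of the even part of $L^2(\R^2)^\kappa$ by
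$$(S\bG)_k(s)=P_k(1-s)\Phi(1-s)\bG_k(1-s),\qquad\Re s=\tfrac12 .$$
The scattering matrix in weight $2k$ is $P_k\Phi$. So the classical inner product formula, obtained by unfolding and moving the contour to the critical line (see \cite{Kubota}, and \cite[\S2]{KM} for the computation in this form), gives
\begin{equation}\label{eq:var}
\operatorname{Var}(\Theta\bG)\ll\|\bG+S\bG\|_2^2+\sum_{j\geq1}\sum_kP_k(s_j)\|\bG_k(s_j)\|^2 .
\end{equation}
The formula is usually stated for functions with compact support in $\R^2\setminus0$. Inequality \eqref{eq:var} extends to Schwartz functions by truncation and Fatou's lemma.

\subsection{The formula}
Let $\nu=(\nu_\fb)$ be a $\kappa$-tuple of smooth even functions with compact support in $\R\setminus0$. Set
$$\cP_\nu(F)=\sum_\fb\sum_{x\in V_\fb/\pm}\int_\R\nu_\fb(\theta)\hat F(\theta x)\,d\theta,\qquad\tilde\nu(s)=\int_0^\infty\nu(\theta)\theta^{2s-2}d\theta,$$
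and let $\be$ be the first basis vector of $\C^\kappa$.

\begin{lem}\label{lem:Poisson}
Let $R\geq1$ and $B\geq1/R$. If $F$ has width $R$ and bandwidth $B$, then
$$\mu(F)=\rho\int F+\cP_\nu(F)+O(R\,\cE),$$
where
$$\cE^2=RB\int_\R\frac{\|\psi(t)\be-\tilde\nu(\frac12+it)\|^2}{(1+|t|/RB)^2}\,dt+(1+B)^4\Big(R^{2s_*}+R^2\sum_{j\geq0}\|\tilde\nu(1-s_j)\|^2\Big).$$
\end{lem}

\begin{proof}
All three terms vanish on odd functions, so we may take $F$ even. Equip the even Schwartz functions with the Hilbert norm
$$\|F\|_*^2=\sum_{|\alpha|\leq3}B^{-2|\alpha|}\int|\partial^\alpha F(y)|^2(1+|y|/R)^{10}dy .$$
A function as in the lemma is reproduced by convolution with a Schwartz kernel at scale $1/B\leq R$, so it has $\|F\|_*\ll R$.

For any even Schwartz function $F$, put
$$\bF=F\be,\qquad\bF^*(x)=\int_0^\infty\nu(\theta)\hat F(\theta x)\,d\theta,\qquad\cR F=\Theta(\bF-\bF^*)-\rho\int F .$$
We must show that $|\cR F(I)|\ll\cE\|F\|_*$. We first bound the Hilbert--Schmidt norm of $\cR$.

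We have $\bF^*_k(s)=\tilde\nu(1-s)\hat F_k(s)$. On the critical line, \eqref{eq:Hankel} gives $(S\bF)_k(s)=\Psi(1-s)\be\,\hat F_k(s)$ and $|\hat F_k(s)|=|F_k(1-s)|$. Since $(I+S)(\bF-\bF^*)=(I+S)(S\bF-\bF^*)$, it follows from \eqref{eq:var} that
\begin{multline}\label{eq:RF}
\|\cR F\|_2^2\ll\int_\R\|\psi(t)\be-\tilde\nu(\tfrac12+it)\|^2\sum_k|F_k(\tfrac12+it)|^2dt\\
+\sum_{j\geq1}\sum_kP_k(s_j)|F_k(s_j)|^2+\sum_{j\geq0}\|\tilde\nu(1-s_j)\|^2\sum_k|\hat F_k(s_j)|^2 .
\end{multline}
Here the term $j=0$ accounts for the mean of $\Theta\bF^*$.

Let $(F^{(n)})$ be an orthonormal system for $\|\cdot\|_*$. By Parseval in $k$ and Bessel's inequality in $n$, the sum $\sum_{n,k}|F^{(n)}_k(s)|^2$ is at most $\sup_\omega\|\ell_{s,\omega}\|^2$, where we take the norm dual to $\|\cdot\|_*$. The one-dimensional Sobolev inequality, applied transversally to a ray, gives
$$\int_0^\infty|\partial^\alpha F(re^{i\omega})|^2(1+r/R)^{10}dr\ll B^{2|\alpha|+1}\|F\|_*^2,\qquad|\alpha|\leq1 .$$
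By Cauchy--Schwarz, $\|\ell_{s,\omega}\|^2\ll R^{4\Re s-1}B$ for $\frac12\leq\Re s\leq1$. On the critical line, an integration by parts also gives $\|\ell_{s,\omega}\|^2\ll(RB)^3|s|^{-2}$. Thus
$$\sum_{n,k}|F^{(n)}_k(\tfrac12+it)|^2\ll RB\,(1+|t|/RB)^{-2}.$$

Next let $s=s_j$ with $j\geq1$. The functional $F\mapsto F_k(s)$ is integration against a function of modulus $|y|^{2s-2}/2\pi$, so its squared norm is $O(R^{4s-2})$. We use this for $|k|\leq RB$, and the bound on $\ell_{s,\omega}$ for the other $k$. Since $P_k(s)\ll(1+|k|)^{1-2s}$, we get
$$\sum_{n,k}P_k(s)|F^{(n)}_k(s)|^2\ll R^{4s-2}(RB)^{2-2s}+(RB)^{1-2s}R^{4s-1}B\ll R^{2s}B^{2-2s}.$$
Finally, $|\hat F(\xi)|\ll R\|F\|_*(1+|\xi|/B)^{-3}$, so $F\mapsto\ell_{s_j,\omega}(\hat F)$ has squared norm $O(R^2(1+B)^4)$ for each $j\geq0$. Summing \eqref{eq:RF} over $n$ now yields
$$\sum_n\|\cR F^{(n)}\|_2^2\ll\cE^2 .$$

Choose the $F^{(n)}$ so that their span is dense in the even Schwartz space. Then
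$$\Lambda(g):=\sup_{\|F\|_*=1}|\cR F(g)|\qquad\text{satisfies}\qquad\Lambda(g)^2\leq\sum_n|\cR F^{(n)}(g)|^2 .$$
We have $\cR F(I)=\cR(F\circ g)(g)$, and $\|F\circ g\|_*\ll\|F\|_*$ for $g$ in a fixed compact neighborhood $U$ of $I$. Hence $\Lambda(I)^2\ll\int_U\Lambda(g)^2dg\ll\cE^2$, as required.
\end{proof}

Taking $\nu=0$, we find that if $F$ has width $R$ and bandwidth $B\in[1/R,1]$, then
\begin{equation}\label{eq:coarse}
\mu(F)=\rho\int F+O(R^2B+R^{1+s_*}).
\end{equation}

\section{Lower bound on the oscillation}\label{sec:lower}

In this section we prove Theorem \ref{thm:lower}. Suppose, to the contrary, that $\Delta(W)\leq W^{-d}$ for each $W\in\{X,Y,Z\}$. Throughout, $A$ is sufficiently large in terms of $\Gamma$ and $d$, and $X$ is sufficiently large in terms of $A$.

\subsection{Plane waves}
Let $\mathcal I=\{t:R^{1/2}\leq|t|\leq RZ\}$, and for $\theta\neq0$ define
$$\nu(\theta)=\frac1\pi\int_{\mathcal I}\psi(t)\be\,|\theta|^{-2it}dt,\qquad\chi_W(\theta)=\chi\Big(\frac{\log|\theta|}{\log W}\Big).$$
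We write $\cP_W$ for $\cP_{\nu\chi_W}$. We claim that if $F$ has width $R$ and bandwidth $B\in[1,Z^{1/2}]$, then
\begin{equation}\label{eq:Poisson}
\mu(F)=\rho\int F+\cP_W(F)+O(R^2BW^{-d}),\qquad W\in\{X,Y,Z\}.
\end{equation}

Indeed, for all complex $t$,
$$\widetilde{\nu\chi_W}(\tfrac12+it)=\int_{\mathcal I}\psi(\tau)\be\,k_W(t-\tau)\,d\tau .$$
By the rapid decay of $k_W$, this is $O(R^{-10})$ at the points $\frac12+it=1-s_j$. For real $t$ it is bounded, and it equals $(\psi*k_W)(t)\be+O(R^{-10})$ when $2R^{1/2}\leq|t|\leq RZ/2$. Splitting this range dyadically beyond $RB$, we see that it contributes $O(RBW^{-2d})$ to the integral in Lemma \ref{lem:Poisson}. The other $t$ contribute $O(R^{1/2}+RB^2/Z)=O(RBZ^{-1/2})$. As $BR^{s_*-1}\leq Z^{-1/4}$ for $A$ large, \eqref{eq:Poisson} follows.

For a function $a$ on $\R$ with $\hat a$ supported in $Y^{-2}\leq|\theta|\leq Y^2$, put
$$\cW_\fb(a)=\int_\R\nu_\fb(\theta)\hat a(\theta)\,d\theta .$$
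The terms of $\cP_X$ and $\cP_Y$ have this form. To be precise, let $F$ have width $R$, let $x\in V_\fb$ and $W\in\{X,Y\}$, and define $a$ by
\begin{equation}\label{eq:profile}
\hat a(\theta)=R^{-1}W^{-4}\chi_W(\theta)\hat F(\theta x).
\end{equation}
Then the term of $\cP_W(F)$ indexed by $x$ is $RW^4\cW_\fb(a)$, and $a$ has width $R|x|$. For the second assertion, note that $\hat F(\theta x)$ is the Fourier transform of the push-forward of $F(y)dy$ under $y\mapsto x\wedge y$, whose density is $O_j(R(1+|c|/R|x|)^{-j})$. The inverse Fourier transform of $\chi_W$ is $O_j(W^2(1+|c|/W^2)^{-j})$, and we convolve the two bounds.

The next lemma says that the correlation of $V_1$ with the plane wave $a(x\wedge y)$ depends on $x$ essentially only through its cusp. Fix a Schwartz function $h\geq0$ on $\R$ with integral $1$ and bandwidth $1$.

\begin{lem}\label{lem:transfer}
Let $L\leq Z^{d/8}$ and $R\leq C\leq RL$, and put $r=C/L$. Let $a$ have width $C$, with $\hat a$ supported in $Y^{-2}\leq|\theta|\leq Y^2$. For $x\in V_\fb$ with $|x_2|\leq L\leq x_1\leq2L$, the function
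$$F_x(y)=a(x\wedge y)\,h(y_1/r)$$
has width $r$, and
$$\mu(F_x)=\frac r{x_1}\cW_\fb(a)+O(r^2Z^{-d/2}).$$
\end{lem}

\begin{proof}
The width follows from $|y_2|/r\leq|x\wedge y|/C+|y_1|/r$. Changing variables to $(x\wedge y,y_1)$ gives
$$\hat F_x(\theta x+\tau e_2)=\frac r{x_1}\hat a(\theta)\hat h(-r\tau).$$
Thus $\int F_x=0$ and $F_x$ has bandwidth $O(LY^2)$. Apply \eqref{eq:Poisson} with $W=Z$. If $x'\in V$ is not $\pm x$ and $|\theta'|\geq Z^{-2}$, then by \eqref{eq:sep} the vector $\theta'x'$ has coordinate
$$|\tau|=|\theta'|\,|x\wedge x'|/x_1\geq(2LZ^2)^{-1}>1/r .$$
So only the term indexed by $x$ survives, and it equals $r\cW_\fb(a)/x_1$. Since $R\leq rL$, the error is $O(r^2L^3Y^2Z^{-d})=O(r^2Z^{-d/2})$.
\end{proof}

\subsection{Progressions in a non-arithmetic orbit}
Non-arithmeticity enters only through the following lemma.

\begin{lem}\label{lem:Dio}
There is $D=D(\Gamma)\geq1$ with the following property. For each cusp $\fb$ there is $c_0\neq0$ such that, for every sufficiently large $Q$, we can find a real number $\alpha$ and an integer $1\leq q\leq Q$ with
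$$|\alpha|\leq Q^D,\qquad Q^{-D}\leq\|q\alpha\|_\T\leq Q^{-1},$$
for which every $c_0(1+n\alpha)$, $n\in\Z$, is the second coordinate of a vector in $V_\fb$.
\end{lem}

\begin{proof}
By Takeuchi's criterion \cite{Takeuchi}, a lattice in which all squared traces are rational integers is arithmetic. So we may fix $\gamma\in\Gamma$ with $\tau=(\operatorname{tr}\gamma)^2\notin\Z$. Put $b_k=(e_1\wedge\gamma^ke_1)^2$. Then $b_1\neq0$, because elements fixing a cusp have trace $\pm2$. By Cayley--Hamilton, $b_k=b_1p_k(\tau)$, where $p_k\in\Z[t]$ is monic of degree $k-1$ with coefficients $e^{O(k)}$, and $p_2(t)=t$.

We claim that, for $D$ large, some $b_k$ with $k\leq10\log Q$ is not within $2Q^{-D}$ of a fraction with denominator at most $Q^2$. Otherwise, let $r_k$ be such fractions. Then $r_1\neq0$, and $t=r_2/r_1=\tau+O(Q^{-D})$ has denominator $m$ with $2\leq m\ll Q^4$. Take the least $k$ with $m^{k-1}\geq Q^5$, so that $k\leq10\log Q$ and $m^{k-1}\ll Q^9$. The denominator of $p_k(t)$ is exactly $m^{k-1}$, so that of $r_1p_k(t)$ is $\gg Q^3$ and $\ll Q^{11}$. Hence $r_1p_k(t)\neq r_k$, and
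$$Q^{-13}\ll|r_1p_k(t)-r_k|\ll e^{O(k)}Q^{-D}.$$
This is impossible for $D$ large, which proves the claim.

For the $k$ given by the claim, put $f=\gamma^ke_1$. Fix $x\in V_\fb$ with $c_0:=x_2\neq0$. The vectors $x+n(f\wedge x)f$ lie in $V_\fb$ and have second coordinates $c_0(1+n\alpha)$, where $\alpha=(f\wedge x)f_2/c_0$. Replacing $x$ by $x+c_0e_1\in V_\fb$ replaces $\alpha$ by $\alpha-b_k$. So for one of these two choices, $\alpha$ is not within $Q^{-D}$ of a fraction with denominator at most $Q$. Dirichlet's theorem then supplies $q$. Finally, $|\alpha|\leq e^{O(k)}\leq Q^D$ for $D$ large.
\end{proof}

\subsection{Counting points near parallel lines}
We now show that $\cW_\fb$ is small on functions whose Fourier transform has bounded $L^1$ norm.

\begin{lem}\label{lem:lines}
Let $C=RY^3$ and $\delta=Y^{-15}$. Suppose that $a$ has width $C$, that $\hat a$ is supported in $Y^{-2}\leq|\theta|\leq Y^2$, and that $\|\hat a\|_1\leq1$. Then $|\cW_\fb(a)|<\delta C$ for every $\fb$.
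\end{lem}

\begin{proof}
Suppose that $|\cW_\fb(a)|\geq\delta C$. Set
$$Q=\delta^{-20},\qquad J=\lceil\delta^{-4}\rceil,\qquad L=Q^{2D+4},\qquad r=C/L,\qquad r_1=r/\delta .$$
For $A$ large we have $L\leq Z^{d/8}$. Take $c_0,\alpha,q$ from Lemma \ref{lem:Dio}, and let $c_j=c_0(1+j\alpha)$ for $1\leq j\leq J$. We omit the one possible index with $c_j=0$. Then $0<|c_j|\leq Q^{D+1}$.

Choose a vector of $V_\fb$ with second coordinate $c_j$. Its translates by $c_j\Z e_1$ lie in $V_\fb$, and $M_j\gg Q^{D+3}$ of them have first coordinate in $[L,2L]$. Let $G_j$ be the average of $F_x$ over these $M_j$ vectors. By Lemma \ref{lem:transfer}, $|\mu(G_j)|\gg\delta r^2$. As $G_j$ has width $r$, the points outside $\Omega=\{v\in V_1:|v|\leq r_1\}$ contribute only $O(\delta^2r^2)$. Fourier inversion and summation of a geometric series give
$$|G_j(v)|\ll\int|\hat a(\theta)|\min\Big(1,\frac1{M_j\|\theta c_jv_2\|_\T}\Big)d\theta .$$

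Let $m$ be the product of $|\hat a(\theta)|d\theta$ with $r_1^{-2}$ times counting measure on $\Omega$. It has total mass $O(1)$. Outside the set
$$E_j=\{(\theta,v):\|\theta c_jv_2\|_\T\leq Q^{-D-2}\},$$
the minimum above is $O(1/Q)$. It follows that $m(E_j)\gg\delta^3$. By Cauchy--Schwarz,
$$\sum_{i,j}m(E_i\cap E_j)\gg\Big(\sum_jm(E_j)\Big)^2,$$
and the diagonal terms are negligible since $\sum_jm(E_j)\gg\delta^{-1}$. Thus $m(E_i\cap E_j)\gg\delta^6$ for some $i\neq j$. We may therefore fix $\theta$ in the support of $\hat a$ such that $(\theta,v)\in E_i\cap E_j$ for $\gg\delta^6r_1^2$ points $v\in\Omega$.

Let $p$ be the integer nearest to $q\alpha$, and put
$$\lambda=\theta\big((q+pj)c_i-(q+pi)c_j\big)=\theta c_0(i-j)(q\alpha-p).$$
The second expression gives $Y^{-2}Q^{-D}\ll|\lambda|\ll Y^2J/Q\ll\delta^{15}$. The integer coefficients in the first are $O(JQ^{D+1})$, so all of our points satisfy $\|\lambda v_2\|_\T\ll\delta^{16}$. They therefore lie near a family of widely spaced horizontal lines.

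To see that there are too many of them, let $K=\lceil\delta^{-7}\rceil$. Fix a Schwartz function $h_2\geq0$ on $\R^2$ of bandwidth $1$ with $h_2\geq1$ on the unit disc, and set
$$F(y)=h_2(y/r_1)\Big|\frac1K\sum_{k=1}^Ke(k\lambda y_2)\Big|^2 .$$
Then $F\gg1$ at each of our points, so $\mu(F)\gg\delta^6r_1^2$. On the other hand $r_1\geq R^{1/2}$, so that $|\lambda|>1/r_1$ and $\int F\ll r_1^2/K$. Also $F$ has width $r_1$ and bandwidth $\delta^7$. By \eqref{eq:coarse},
$$\mu(F)\ll\delta^7r_1^2+r_1^{1+s_*}\ll\delta^7r_1^2,$$
which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
We construct a function that violates Lemma \ref{lem:lines}, in three steps.

\emph{Step 1: the orbit correlates with a plane wave.}
Fix a non-zero smooth bump function $w\geq0$ supported in the unit disc, and let
$$F_0(y)=w(y/R)\min\big(1,\epsilon^{-1}\operatorname{dist}(y,V_1)\big).$$
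Then $\mu(F_0)=0$. The $\epsilon$-neighborhood of $V_1$ meets the disc of radius $R$ in area $O(\epsilon^2R^2)$, so $\int F_0\gg R^2$ if $\epsilon$ is a small constant. Convolve $F_0$ with a fixed band-limited Schwartz kernel of integral $1$, rescaled to have bandwidth $B_0$. This changes $F_0$ by $O_j((\epsilon B_0)^{-1}(1+|y|/R)^{-j})$. Taking $B_0$ to be a large constant, we obtain a function $F_1$ of width $R$ and bandwidth $B_0$ with
$$\Big|\mu(F_1)-\rho\int F_1\Big|\gg R^2 .$$

By \eqref{eq:Poisson}, $|\cP_X(F_1)|\gg R^2$. Only the $O(X^4)$ vectors with $|x|\leq B_0X^2$ contribute, so one term is $\gg R^2X^{-4}$. Then \eqref{eq:profile} gives a cusp $\fb$ and a function $a$ of width $C=RX^2$, with $\hat a$ supported in $X^{-2}\leq|\theta|\leq X^2$, such that
$$|\cW_\fb(a)|\gg X^{-10}C .$$

\emph{Step 2: it correlates with a product of two plane waves.}
Let $L=X^{40}$ and $r=C/L$, and abbreviate $h(y_1/r)$ to $h_r$. Fix a vector of $V_\fb$ with second coordinate $c_0\neq0$. Let $G(y)$ be the average of $a(x\wedge y)$ over its $\asymp L$ translates $x$ by $c_0\Z e_1$ with $L\leq x_1\leq2L$. Lemma \ref{lem:transfer} gives $|\mu(h_rG)|\gg X^{-10}r^2$. The function $h_r|G|^{1/2}$ has width $r$, and $\mu$ is a positive measure. So by H\"older's inequality,
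$$X^{-10}r^2\ll\mu(h_r|G|^{1/2})^{2/3}\,\mu(h_r|G|^2)^{1/3}\ll r^{4/3}\mu(h_r|G|^2)^{1/3}.$$
Thus $\mu(h_r|G|^2)\gg X^{-30}r^2$. When we expand the square, the diagonal terms contribute $O(r^2/L)$. Hence there are two linearly independent translates $x,x'$ for which
$$F(y)=a(x\wedge y)\,\overline{a(x'\wedge y)}\,h(y_1/r)$$
satisfies
\begin{equation}\label{eq:cross}
|\mu(F)|\gg X^{-30}r^2=X^{-106}R^2 .
\end{equation}

\emph{Step 3: a third direction.}
The function $F$ has width $R$ and bandwidth $O(X^{42})$. Writing $F=F_2\,h_r$, we have
$$\hat F(\xi)=\int_{-1}^1\hat h(\tau)\hat F_2(\xi+\tau e_2/r)\,d\tau,\qquad\hat F_2(\theta x+\theta'x')=\frac{\hat a(\theta)\overline{\hat a(-\theta')}}{|x\wedge x'|}.$$
In the basis $x,x'$, the coordinates of $e_2/r$ are $O(L/r)$, which is less than $X^{-2}$. So $\hat F$ vanishes on the lines $\R x$ and $\R x'$, and in particular $\int F=0$. By \eqref{eq:sep}, any $z\in V$ off these lines has both coordinates at least $1/|x\wedge x'|$ in absolute value. Cauchy--Schwarz and Plancherel then give
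\begin{equation}\label{eq:L1}
\int_\R|\hat F(\theta z)|\,d\theta\ll\|a\|_2^2\ll RX^2 .
\end{equation}

Apply \eqref{eq:Poisson} with $W=Y$. For $A$ large, the error $O(R^2X^{42}Y^{-d})$ is negligible compared with \eqref{eq:cross}. Only the $O(Y^6)$ vectors with $|z|\leq Y^3$ contribute to $\cP_Y(F)$. So the term indexed by some such $z$, say $z\in V_{\fb'}$, is at least $R^2Y^{-7}$ in absolute value.

Let $a'$ be the function attached to $F$, $z$ and $W=Y$ by \eqref{eq:profile}. It has width $RY^3$, and
$$|\cW_{\fb'}(a')|\geq RY^{-11}=Y^{-14}\cdot RY^3 .$$
By \eqref{eq:L1}, $\|\hat a'\|_1\ll X^2Y^{-4}$, which is less than $1$. This contradicts Lemma \ref{lem:lines}, and Theorem \ref{thm:lower} follows. \qed

\section{Upper bound on the oscillation}\label{sec:upper}

We now prove Theorem \ref{thm:upper}. Write
$$\Phi(s)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\cL(s).$$
The entries of $\cL$ are Dirichlet series $\sum_ca(c)c^{-2s}$ over a discrete set of $c\geq1$, absolutely convergent for $\Re s>1$. By Stirling's formula, $\Psi(\sigma+it)$ is $\cL(\sigma+it)$ times a scalar of size $\asymp|t|^{2\sigma-3/2}$, for $\frac12\leq\sigma\leq1$ and $|t|\geq1$. We need Selberg's mean square bound.

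\begin{thm}[{\cite[Lemma 3]{Selberg}}]\label{thm:ms}
For any $\epsilon>0$, uniformly in $\sigma\geq\frac34+\epsilon$ and $T\geq2$,
$$\int_1^T\|\cL(\sigma+it)\|^2dt\ll_\epsilon T .$$
\end{thm}

Let $H=W^{2d}$, where $d\leq\frac14$ is chosen below. Then $R^{2\eta}\leq H\leq Z^{1/2}$. Let $R\leq T\leq RZ$. Call a number $t_0$ with $R^{1/2}\leq|t_0|\leq T$ \emph{good} if, for all $|t-t_0|\leq4H$,
\begin{enumerate}
\item[(i)] $\varphi(\sigma+it)\neq0$ for $\frac12\leq\sigma<\frac34-\eta$, and
\item[(ii)] $\|\cL(\frac34+\eta+it)\|\leq H$.
\end{enumerate}
The zeros in (i) are reflections of the resonances counted by $N(\frac14+\eta,2RZ)$ or of their conjugates. So (i) fails on a set of measure $O(HR/Z)=O(T/H)$. By Theorem \ref{thm:ms} and the mean value inequality on discs of radius $\eta/2$, the bound in (ii) is violated in $O_\eta(T/H^2)$ unit intervals of $t$. Hence the $t_0$ that are not good have measure $O_\eta(T/H)$.

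\begin{lem}\label{lem:strip}
There is $C_1=C_1(\Gamma)\geq1$ such that, if $t_0$ is good and $R$ is large in terms of $\eta$, then $\Psi$ is holomorphic and $\|\Psi(s)\|\leq H^{C_1}$ in the rectangle $|\Re s-\frac12|\leq\frac1{10}$, $|\Im s-t_0|\leq H$.
\end{lem}

\begin{proof}
The implied constants in this proof are independent of $\eta$ and $d$. For $|\sigma-\frac34|\leq2\eta$ and $|t-t_0|\leq4H$, the scalar relating $\Psi$ and $\cL$, and its inverse, are $H^{O(1)}$.

The function $\log\|\Psi\|$ is subharmonic in the rectangle $\frac12\leq\sigma\leq\frac34+\eta$, $|t-t_0|\leq4H$. It vanishes on the left side, is at most $O(\log H)$ on the right side by (ii), and is at most $O(\log R)$ on the horizontal sides. Seen from $|t-t_0|\leq3H$, the horizontal sides have harmonic measure $O(e^{-H})$. Therefore
\begin{equation}\label{eq:right}
\|\Psi(\sigma+it)\|\leq H^{O(1)}\qquad\text{for }\tfrac12\leq\sigma\leq\tfrac34+\eta,\ |t-t_0|\leq3H .
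\end{equation}

Let $\sigma'=\frac34-2\eta$ and $f(s)=\det\cL(s)\prod_j(1-s_j/s)^\kappa$. This function is holomorphic and of polynomial growth in $\Re s\geq0.7$. Since $\det\cL$ is a non-zero Dirichlet series, $|f|\gg1$ on a fixed vertical line far to the right. At a point of that line, $\log|f|$ is at most the Poisson integral of its values on $\Re s=\sigma'$. For $|t-t_0|\leq2H$, this gives
$$\int_\R\frac{\log^+|1/f(\sigma'+i\tau)|}{1+(t-\tau)^2}\,d\tau\ll1+\int_\R\frac{\log^+|f(\sigma'+i\tau)|}{1+(t-\tau)^2}\,d\tau\ll\log H .$$
Here we used \eqref{eq:right} for $|\tau-t_0|\leq3H$, and polynomial growth elsewhere. By Cramer's rule and \eqref{eq:right},
\begin{equation}\label{eq:inverse}
\int_{|\tau-t_0|\leq2H}\frac{\log^+\|\Psi(\sigma'+i\tau)^{-1}\|}{1+(t-\tau)^2}\,d\tau\ll\log H .
\end{equation}

By (i), $\log\|\Psi^{-1}\|$ is subharmonic for $\frac12\leq\sigma\leq\sigma'$, $|t-t_0|\leq2H$, and it vanishes on the left side. Since $\varphi$ has finite order, we can move each horizontal side inwards by at most $1$ so that $\log\|\Psi^{-1}\|\leq R^{O(1)}$ on it. Seen from a point with $\sigma\leq0.6$ and $|t-t_0|\leq H$, these sides have harmonic measure $O(e^{-H})$, while the harmonic measure on the right side has density $O(e^{-|t-\tau|})$. So \eqref{eq:inverse} gives $\|\Psi^{-1}\|\leq H^{O(1)}$ at such points. The lemma follows from this, \eqref{eq:right}, and the functional equation $\Psi(1-\bar s)=\overline{\Psi(s)}^{\,-1}$.
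\end{proof}

To finish, put $\ell=\log W$ and $K(z)=-\int_1^2\chi'(u)e^{2izu}du$. Then $K(0)=1$, and $K(z)\ll_je^{-2\Im z}(1+|z|)^{-j}$ for $\Im z\geq0$. Integration by parts shows that
$$k_W(z)=\frac{K(\ell z)-K(-\ell z)}{2\pi iz}.$$
Let $t_0$ be good. In the integral $\psi*k_W(t_0)=\int\psi(t_0+z)k_W(z)\,dz$, restrict to $|z|\leq H$ at a cost of $O(H^{-1})$, and indent the path below $0$. Keeping the endpoints fixed, move the term with $K(\ell z)$ to $\Im z=\frac1{10}$ and the term with $K(-\ell z)$ to $\Im z=-\frac1{10}$. The first shift crosses the pole at $0$, which contributes $\psi(t_0)$. By Lemma \ref{lem:strip} and the decay of $K$,
$$\|\psi(t_0)-\psi*k_W(t_0)\|\ll H^{C_1}W^{-1/5}+H^{-1}.$$
With $d=1/(10C_1+10)$, the right side is $O(H^{-1})$. For the $t_0$ that are not good, the left side is $O(1)$. Hence $\Delta(W)^2\ll_\eta H^{-1}=W^{-2d}$, which proves Theorem \ref{thm:upper}. \qed

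\section{Resonances: Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}\label{sec:proof}

Take $d$ from Theorem \ref{thm:upper}, and let $A$ be given by Theorem \ref{thm:lower} with $d/2$ in place of $d$. For $T$ large, set
$$X=T^{\eta/d},\qquad Y=X^A,\qquad Z=Y^A,\qquad R=T/2Z .$$
If $\eta\leq\eta_0$ with $\eta_0$ small, then $R\geq Z^A$. Suppose that $N(\frac14+\eta,T)\leq R/Z$. Then Theorem \ref{thm:upper} gives $\Delta(W)\leq W^{-d/2}$ for $W=X,Y,Z$ once $T$ is large, contrary to Theorem \ref{thm:lower}. Therefore
$$N(\tfrac14+\eta,T)>R/Z=\tfrac12T^{1-2A^2\eta/d},$$
and \eqref{eq:main} holds with $C_0=3A^2/d$. Choosing $\eta\leq\eta_0$ with $\eta<1/C_0$, we get $\beta_\infty\geq\frac14+\eta$. This proves Theorem \ref{thm:main}.

\medskip

For the corollary, keep this $\eta$. Every pole of $\varphi$ is a pole of some Eisenstein series. So there is a cusp $\fa$ for which $E_\fa(z,s)$ has infinitely many poles in $\Re s>\frac14+\eta$. Their leading Laurent coefficients are countably many non-zero real analytic functions of $z$. Almost every $z$ is a zero of none of them. By Baire's theorem, some smooth $f$ supported in a fixed disc pairs non-trivially with all of them.

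Consequently, for this $f$ and for almost every $g$, the Mellin transforms
\begin{align*}
\int_0^\infty\int_0^1f(\sigma_\fa(x+iy))\,dx\ y^{s-2}dy&=\int_{\Gamma\backslash\bH}f(z)E_\fa(z,s)\frac{dx\,dy}{y^2},\\
s\int_0^\infty\#\{v\in V_\fa:|g^{-1}v|\leq R\}\,R^{-2s-1}dR&=E_\fa(g\cdot i,s),
\end{align*}
defined at first for $\Re s>1$, have infinitely many poles in $\Re s>\frac14+\eta$. Either of the expansions in Corollary \ref{cor} would leave the corresponding transform with only finitely many poles there. \qed

\section{Sharpness}\label{sec:sharp}

For $\Gamma=\SL_2(\Z)$ we have $\Psi(s)=\zeta(2-2s)/\zeta(2s)$, and under the Riemann hypothesis $N(\frac14,T)=0$. So one does not expect to be able to drop the hypothesis of non-arithmeticity. The step that fails for this group is Lemma \ref{lem:Dio}, since all second coordinates are integers. For the same reason, our argument does not cover arithmetic lattices that are not congruence groups.

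We do not prove the expected equality $\beta_\infty=\frac12$ for non-arithmetic lattices. Our gain over $\frac14$ is small and depends on $\Gamma$. On the other hand, the exponent in \eqref{eq:main} tends to $1$ as $\eta\to0$, and to go beyond $1$ would be to prove that equality: if $\beta_\infty<\frac12$, then \eqref{eq:Selberg} gives $N(\sigma,T)\ll T\log T$ for every $\sigma$.

\end{document}
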